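# Full-size echoes: no rate of inviscid damping for smooth perturbations of Couette flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the 2D Euler equations on $\mathbb T\times\mathbb R$, we construct compactly supported perturbations of Couette flow, of size $\varepsilon$ in any prescribed weighted Sobolev norm, whose vertical velocity has size $\varepsilon$ at any prescribed sufficiently late time. Hence nonlinear inviscid damping holds at no rate in any Sobolev space. It follows that generic data in $H^s$, $3\le s\le\infty$, violate any given rate of decay. It also follows that some perturbations which are small in $C_b^\infty$ do not damp at all in the supremum norm.

## 1. Introduction

On $\mathbb M=\mathbb T\times\mathbb R$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, write the velocity of an ideal fluid as $(y,0)+u$. Then
$$\partial_tu+y\partial_xu+(u_2,0)+u\cdot\nabla u+\nabla P=0,\qquad \operatorname{div}u=0. \tag{1.1}$$
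The vorticity $\omega=\partial_xu_2-\partial_yu_1$ is transported, and (1.1) is globally well posed in $H^s$ for $s\ge3$. The linearized equation satisfies Orr's estimate $\|u_2(t)\|_{L^2}\lesssim t^{-2}\|\omega_0\|_{H^2}$. This decay is called inviscid damping.

### Previous results

Bedrossian and Masmoudi [BM] proved nonlinear damping at the rate $t^{-2}$ for small localized data smoother than Gevrey class 2. For channels and monotone shears see [IJ1, IJ2, MZ, HIZ]. All these results require Gevrey regularity. Two kinds of obstruction were known.

* For vorticity small in $H^s$ with $s<3/2$, there are non-shear steady states and travelling waves near Couette flow (Lin–Zeng [LZ], Castro–Lear [CL]). Lin and Zeng also showed that in the channel such structures do not exist for $s>3/2$.
* Deng and Masmoudi [DM] proved finite-time inflation of a high Sobolev norm of the vorticity, for data just below Gevrey class 2. Their amplified component stays smaller in $L^2$ than a large negative power of time, so it does not disturb the decay of the velocity.

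Damping also survives the echo chains in the linear model of Deng–Zillinger [DZ]. For Vlasov–Poisson, Luo [Lu] extended Bedrossian's echo construction [Be] to infinite-time norm growth, and the field still decays. The non-damping results of Guo–Luo [GL] concern non-periodic domains and a different mechanism.

To my knowledge, it has remained open whether the velocity near Couette flow obeys any decay estimate for data that are small in a high Sobolev norm. We show that it does not.

### New results

Put $\|f\|_{H^m_\ell}=\|\langle y\rangle^\ell f\|_{H^m}$.

**Theorem 1.** *Fix an integer $\ell\ge1$. There are positive constants $\varepsilon_0,c,C_0,C_1,\dots$, depending only on $\ell$, with the following property. For every $m$, every $0<\varepsilon\le\varepsilon_0$ and every $T\ge T_0(\ell,m,\varepsilon)$, there is a divergence-free $u_0\in C_c^\infty(\mathbb M)$ with*
$$\|u_0\|_{H^j_\ell}\le C_j\varepsilon\qquad(0\le j\le m),$$
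*whose solution satisfies*
$$\|u_2(t)\|_{L^2(\mathbb T\times[-1,1])}\ge c\varepsilon\quad\text{for }|t-T|\le c,\qquad \|\partial_x\omega(T)\|_{L^2}\ge c\varepsilon^2T .$$

Here $\varepsilon$ stays fixed as $T\to\infty$. Thus, on every ball about $0$ in $H^m_\ell$, the supremum of $\|u_2(t)\|_{L^2}$ is bounded below for all large $t$. The trivial bound $\|u_2(t)\|_{L^2}\le\|\omega_0\|_{L^2}$ is therefore of the right order.

**Theorem 2.**

*(a) Let $s\in\{3,4,\dots,\infty\}$, and let $\varrho(t)>0$ tend to $0$. For a residual set of divergence-free $u_0\in H^s(\mathbb M)$, and so for generic data in every neighbourhood of $0$,*
$$\limsup_{t\to\infty}\frac{\|u_2(t)\|_{L^2}}{\varrho(t)}=\infty,\qquad \limsup_{t\to\infty}\frac{\|\partial_x\omega(t)\|_{L^2}}{t\,\varrho(t)}=\infty .$$

*(b) For every $m$ and $\delta>0$, there is a global smooth solution with $\|u_0\|_{C^m}\le\delta$ and*
$$\liminf_{t\to\infty}\|u_2(t)\|_{L^\infty}>0 .$$
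*The solution and all its spatial derivatives are bounded on bounded time intervals, and $u_2$ has zero mean in $x$.*

Growth of $\partial_x\omega$ cannot be removed by any change of variables $x\mapsto x+F(t,y)$. So (a) also gives Sobolev versions, with $\limsup$, of the asymptotic instability and genericity asked about in [DM, §1.3].

The data in Theorem 1 are uniformly localized. Those in Theorem 2 are built by placing such data at widely separated heights, and those in (b) have infinite energy. I do not prove that a single finite-energy solution can have $\|u_2(t)\|_{L^2}\not\to0$, and I do not estimate Gevrey norms.

### Method

Put $z=x-ty$. A vorticity mode $e^{i(kz+nTy)}$ unmixes at time $nT/k$. If its amplitude is $b/T$, it then gives the fluid a kick that shifts the phase of the remaining vorticity by about $b$. This creates new modes of amplitude $\varepsilon b$, so each echo amplifies by about $\varepsilon T$. A full-size echo needs a preceding kick with $b\sim1$, which is beyond the perturbative regime of [DM]. We use three ideas.

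1. A kick at time $T/2$ whose phase comes from a Blaschke factor creates exactly one later resonance, at time $T$.
2. Unwanted resonances at higher orders can be cancelled by smaller, earlier kicks. This gives approximate solutions with error $T^{-N}$ for every $N$.
3. The Cauchy problem may amplify such errors faster than any power of $T$. We remove them by solving a two-point problem in time. It is coercive, and loses only a power of $T$.

The third idea draws on the least action principle [Ar, Br] and on the absence of derivative loss in Lagrangian variables [EM]. Taking the horizontal velocity as a coordinate is Crocco's device, which is related to the kinetic form of the long-wave equations [Za]. High-order approximate solutions follow [Gr, DM]. Solving from large times in an analytic class follows [CM]. For similar Baire arguments see [Ha, AS].

## 2. Shadowing with polynomial loss

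Consider maps
$$\Phi(t,\alpha)=(X,Y)=(\alpha_1+t\alpha_2,\alpha_2)+\varphi(t,\alpha)$$
of $\mathbb M$, with $\varphi,\dot\varphi\in H^3_1$. Put $\{P,Q\}=\partial_1P\,\partial_2Q-\partial_2P\,\partial_1Q$ and
$$J=\{X,Y\},\qquad W=\{X,\dot X\}+\{Y,\dot Y\},\qquad \kappa=\{X,\dot X\}.$$
The functions $J-1$ and $W-1$ are divergences, and have integral zero.

If $J>0$, then $\Phi(t)$ is a proper local diffeomorphism of degree one, hence a diffeomorphism. The velocity $(y,0)+u=\dot\Phi\circ\Phi^{-1}$ satisfies
$$(\operatorname{div}u)\circ\Phi=\dot J/J,\qquad \omega\circ\Phi=1-W/J. \tag{2.1}$$
So if $J$ and $W$ are independent of $t$, then $\omega$ is transported and $u$ is its decaying Biot–Savart field. That is, $u$ solves (1.1). We write $J_0,W_0$ for the values at $t=0$.

**Lemma 3.** *For $m\ge2$ and $\ell\ge1$ there is $q$ such that the following holds for all large $M$. Let $1\le T\le M$. Let $\varphi$ be continuous and piecewise $C^1$ on $[0,T]$, with $\varphi$ and $\dot\varphi$ bounded by $M$ in $H^{m+4}_{\ell+1}$. Suppose that*
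$$\partial_1X>0,\qquad J,W,\kappa\in[0.9,1.1], \tag{2.2}$$
$$\|\dot J\|_{H^{m+1}_{\ell+1}}+\|W-W_0\|_{H^{m+1}_{\ell+1}}\le\delta\le M^{-3q}.$$
*Then there are $\Xi\in H^1(0,T;H^{m+1}_\ell)$ and a time-independent $W_1\in H^m_\ell$, with norms at most $M^q\delta$, such that*
$$J[\Phi+\Xi]=J_0,\qquad W[\Phi+\Xi]=W_0+W_1 .$$

*Proof.* Write $\Xi=(\nabla\Phi)\nu$ and $\nu=\zeta/J_0$. Let $G=(\nabla\Phi)^{\mathsf T}\nabla\Phi$ and $\nu^\perp=(\nu_2,-\nu_1)$.

We have $d(\dot\Phi\cdot d\Phi)=-W\,d\alpha_1\wedge d\alpha_2$. Up to an exact form, the first variation of $\dot\Phi\cdot d\Phi$ is $\dot\Xi\cdot d\Phi-\Xi\cdot d\dot\Phi$, whose components are $G\dot\nu+W\nu^\perp$. Hence
$$\begin{aligned}J[\Phi+\Xi]&=J+\operatorname{div}(J\nu)+\{\Xi_1,\Xi_2\},\\ W[\Phi+\Xi]&=W-\operatorname{curl}(G\dot\nu+W\nu^\perp)+\textstyle\sum_i\{\Xi_i,\dot\Xi_i\}.\end{aligned}\tag{2.3}$$

*The linear problem.* Let $r_1\in H^1_tH^m_{\ell+1}$ and $r_2\in L^2_tH^m_{\ell+1}$ have spatial integral zero. We solve
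$$\operatorname{div}\zeta=r_1,\qquad-\operatorname{curl}(G\dot\nu+W_0\nu^\perp)=r_2+W_1 \tag{2.4}$$
for $\zeta\in H^1_tH^{m+1}_\ell$ and $W_1\in H^m_\ell$, with a loss $M^C$.

A function in $H^m_{\ell+1}$ of integral zero is the divergence, and also the curl, of a field in $H^{m+1}_\ell$. To see this, invert the Laplacian on the nonzero horizontal modes, and use an antiderivative and Hardy's inequality on the zero mode. Also $\operatorname{curl}\zeta^\perp=-\operatorname{div}\zeta$. So, given $R\in L^2_tH^{m+1}_\ell$, it suffices to find a divergence-free $\zeta$ for which
$$\operatorname{curl}(G\dot\nu+\mu\nu^\perp-R)\ \text{ is independent of }t,\qquad \mu=W_0-\tfrac12J_0\in[0.35,0.65].$$

We impose $\zeta(0)=\zeta(T)=0$. Let $\mathbf P$ be the Leray projection followed by subtraction of the time average. Define $\mathbf A\dot\zeta=G\dot\nu+\mu\nu^\perp$, where $\zeta=\int_0^t\dot\zeta$. It suffices to solve $\mathbf P\mathbf A\dot\zeta=\mathbf PR$ with $\dot\zeta$ in the range of $\mathbf P$.

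Fix $\alpha$ and put
$$\vartheta=\partial_2X/\partial_1X,\qquad e=\nabla X\cdot\dot\nu,\qquad n=\nu_2/\partial_1X .$$
Then $\dot\vartheta=\kappa/(\partial_1X)^2$ and $\dot\nu_1=e/\partial_1X-\vartheta\dot\nu_2$. Two integrations by parts give
$$\int_0^T\nu^\perp\cdot\dot\nu=2\int_0^T\nu_2\dot\nu_1=\int_0^T(2en+\kappa n^2)\ge-\int_0^T\frac{e^2}{\kappa}.$$
Since $|e|\le|(\nabla\Phi)\dot\nu|$ and $\mu/\kappa\le3/4$,
$$\langle\mathbf A\dot\zeta,\dot\zeta\rangle\ge\frac14\iint J_0\,|(\nabla\Phi)\dot\nu|^2\ge M^{-C}\|\dot\zeta\|_{L^2_tL^2}^2 .$$
By Lax–Milgram, $\mathbf K=\mathbf{PAP}+1-\mathbf P$ has an inverse of norm at most $M^C$ on $L^2_tL^2$.

The operator $\mathbf A$ commutes with multiplication by $\alpha_2$, and its commutators with derivatives only differentiate its coefficients. The projection $\mathbf P$ commutes with derivatives. Its symbol is constant on the zero horizontal mode, and has bounded derivatives in the vertical frequency on the other modes. So all iterated commutators of $\mathbf K$ with up to $m+1$ derivatives and $\ell$ factors $\alpha_2$ are bounded by $M^C$.

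The same holds for $\mathbf K^{-1}$, by the identity $[Z,\mathbf K^{-1}]=-\mathbf K^{-1}[Z,\mathbf K]\mathbf K^{-1}$. This is justified by difference quotients of translations and modulations. Hence $\mathbf K^{-1}$ is bounded by $M^C$ on $L^2_tH^{m+1}_\ell$, which solves (2.4).

*The nonlinear problem.* By (2.3), we need (2.4) with
$$\begin{aligned}r_1&=J_0-J-\operatorname{div}((J-J_0)\nu)-\{\Xi_1,\Xi_2\},\\ r_2&=W_0-W+\operatorname{curl}((W-W_0)\nu^\perp)-\textstyle\sum_i\{\Xi_i,\dot\Xi_i\}.\end{aligned}$$
Both have integral zero. Since $H^m$ is an algebra and $2\ell\ge\ell+1$, their norms are at most $M^C(\delta+\delta\|\zeta\|+\|\zeta\|^2)$, with the corresponding bound for differences. The contraction principle finishes the proof. ∎

## 3. The controlled echo chain

Fix $K=\ell+3$ and put
$$h=1/T,\qquad\Theta=\sqrt T,\qquad\Lambda=(\log T)^2,\qquad L=T/(\log T)^3 .$$
In this section $t\in[L,T-L]$. Let $\psi$ be a smooth even cutoff with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

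### 3.1 Equations

We use the full horizontal velocity $v$ as the vertical coordinate. The unknowns are the height $y=v+B$, the vertical velocity $w$, the horizontal acceleration $g$, and a modified pressure $p$. They are functions of $t$ and $(z,V,v)\in\mathbb T^2\times\mathbb R$, to be evaluated at $z=x-tv$ and $V=Tv$.

Let $(k,n,\eta)$ be the dual variables. In the coordinates $(x,v)$, the partial derivatives become $\partial_z$ and
$$D=\partial_v+T\partial_V-t\partial_z,\qquad\text{with symbol } i\xi,\quad\xi=\eta+nT-kt .$$
Note that $\partial_tD=D\partial_t-\partial_z$. We write $\{P,Q\}=P_z\,DQ-DP\,Q_z$. We denote the mean in $z$ by $\overline P$, and put $P_{\ne}=P-\overline P$.

A *state* is a real quadruple $U=(B,w,g,p)$ with $Dw=B_z$ and $\overline w=\overline p=0$. Put $\Gamma=w_t+gDw=w_t+gB_z$. The *residual* $E(U)$ has components
$$E_1=B_t-w+g(1+DB),\qquad E_2=g+p_z-B\Gamma_z,\qquad E_3=(Dp+\Gamma-B\,D\Gamma)_{\ne}.$$

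To interpret these, move particles by $\dot X=v$, $\dot v=g$, and set $Y=v+B$. Then $\dot Y=w+E_1$. Also $\kappa$ is the Jacobian of $\alpha\mapsto(x,v)$, so $\dot\kappa=\kappa\,Dg$. Using $\dot W=\{X,\ddot X\}+\{Y,\ddot Y\}$, we find
$$\begin{aligned}J&=\kappa(1+DB),& W&=\kappa\big(1-w_z+\{B,w\}+\{v+B,E_1\}\big),\\ \dot J&=\kappa\,DE_1,&\dot W&=\kappa\big(DE_2-\partial_zE_3+\{v+B,(\partial_t+gD)E_1\}\big).\end{aligned}\tag{3.1}$$

### 3.2 Function classes

Let $\mathcal A$ be the space defined by the seminorms
$$\sum_{k,n}\int e^{R|k-2n|+\rho(|n|+|\eta|)}\,|\partial_\eta^j\hat\phi(k,n,\eta)|\,d\eta,\qquad R<\infty,\quad\rho<1,\quad j\ge0,$$
where the terms with $n=0$ are omitted if $j>K$. This is an algebra on which derivatives act continuously. Multiplication by $v$ is continuous on the modes $n\ne0$.

We consider families $\phi_T(t)\in\mathcal A$.

* A family is in $\mathcal B$ if each seminorm of each time derivative is at most $C(\log T)^C$, uniformly in $t$.
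* It is in $\mathcal I$ if, in addition, the time integrals of these seminorms obey such bounds.
* It is *negligible* if it lies in $T^{-N}\mathcal B$ for all $N$.

The constants may depend on the seminorm, the derivative and $\varepsilon$.

Call a function *banded* if its spectrum lies in $|k|,|n|,|\eta|\le3\Lambda$. Let $\Pi$ be the multiplier $\mathbf 1_{|k|,|n|\le\Lambda}\,\psi(\eta/\Lambda)$. Then $(1-\Pi)\mathcal B$ is negligible, so we may apply $\Pi$ whenever convenient.

Put $t_{k,n}=nT/k$ and $\mathcal P=\{(k,n):0<n/k<1\}$. Banded modes have the following properties.

* If $(k,n)\notin\mathcal P\cup\{(0,0)\}$, then $|\xi|\ge L/2$.
* For $(k,n)\in\mathcal P$, distinct values of $t_{k,n}$ are $\gg\Theta$ apart, and are at distance $\gg\Theta$ from $L$ and $T-L$.
* For $k\neq0$, the quantities $\langle\xi\rangle$ and $\langle t-t_{k,n}\rangle$ are comparable up to a power of $\Lambda$.

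The last property gives $\langle D\rangle^{-1}\mathcal B\subset\mathcal I$ on the modes $k\ne0$. We also have
$$\mathcal B\mathcal B\subset\mathcal B,\quad\mathcal B\mathcal I\subset\mathcal I,\quad h\mathcal B\subset\mathcal I,\quad\textstyle\int_L^t\mathcal I\subset\mathcal B,\quad D\mathcal B\subset T\mathcal B,\quad D\mathcal I\subset T\mathcal I .$$
The $\eta$-derivatives of all multipliers below obey the bounds stated for the multipliers themselves.

A state has *size $\delta$* if $B,\langle D\rangle w,\langle D\rangle p\in\delta h\mathcal B$ and $g\in\delta h\mathcal I$. A residual has *size $\delta$* if its first two components lie in $\delta h\mathcal I$ and its third lies in $\delta h\mathcal B$.

### 3.3 The leading term

**Kicks.** Consider the system
$$B_t-w+g=r_1,\qquad g+p_z=0,\qquad Dp+w_t=r_3. \tag{3.2}$$
Put $\Delta=k^2+\xi^2$. On the Fourier side, for $k\ne0$, we have $B=\xi w/k$ and $g=-ikp$. The system is then equivalent to
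$$\partial_t(\Delta w)=k\xi r_1+k^2r_3,\qquad\Delta p=i(2kw+kr_1-\xi r_3). \tag{3.3}$$

For a banded mode in $\mathcal P$, let $\psi_{k,n}=\psi((t-t_{k,n})/\Theta)$. The *unit kick* is the following truncated homogeneous solution:
$$(B,w,g,p)=\frac{\psi_{k,n}}{Z}\Big(\frac{\xi}{k\Delta},\frac1\Delta,\frac{2k^2}{\Delta^2},\frac{2ik}{\Delta^2}\Big),\qquad Z(\eta)=\int\frac{2k^2\psi_{k,n}}{\Delta^2}\,dt=\frac{\pi+o(1)}{k^2}.$$
It satisfies $\int g\,dt=1$ and $\int|\partial_\eta^jg|\,dt\le C_j$, with no logarithmic loss.

Apply it as a multiplier to a time-independent banded element of $h\mathcal B$ with modes in $\mathcal P$. The result is a state with $\langle D\rangle^2w,\langle D\rangle^2p\in h\mathcal B$. It solves the homogeneous system (3.2) up to a residual of size $\Theta^{-1}$. Indeed, the cutoff errors are $O(h\Theta^{-2})$ on intervals of length $O(\Theta)$, up to logarithms.

**The main kick.** Let $a>0$ be a small absolute constant. Put $\theta=2z+V$, $\mathfrak a(v)=ae^{-v^2}$, $\chi(v)=(1+v^2)^{-K}$, and
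$$S=2\sum_{j\ge1}\frac{(-\mathfrak a)^j}{j}\sin j\theta\ \in\mathcal A .$$
Then
$$e^{iS}=\frac{1+\mathfrak ae^{-i\theta}}{1+\mathfrak ae^{i\theta}}=\sum_{j\ge-1}a_je^{ij\theta},\qquad a_{-1}=\mathfrak a,\qquad a_j=(1-\mathfrak a^2)(-\mathfrak a)^j\quad(j\ge0).$$
The profiles before and after the kick will be
$$f^-=\varepsilon\chi\cos z,\qquad f^+=\varepsilon\chi\cos(z+S)=\varepsilon\chi\sum_{j\ge-1}a_j\cos\big((2j+1)z+jV\big). \tag{3.4}$$
The term $j=-1$ has critical time $T$. Every other term has critical time below $T/2$.

Let $U^\sharp$ be the unit kick applied to $2h\Pi S$, and let $g^0$ be its component $g$. Put
$$\sigma(t,\theta,v)=\frac T2\int_L^tg^0\,dt' .$$
Then $\sigma=0$ for $t\le T/2-2\Theta$, and $\sigma=\Pi S$ for $t\ge T/2+2\Theta$. Each seminorm of $Tg^0$ has time integral $O(a)$.

Let $\Psi_t$ be composition with the shift $z\mapsto z+\sigma$ at fixed $(\theta,v)$. It multiplies the part of a function with $k-2n=d$ by $e^{id\sigma}$, at a cost $Ce^{C|d|}$. Since $R$ is arbitrary in the definition of $\mathcal A$, the operators $\Psi_t^{\pm1}$ preserve $\mathcal B$ and $\mathcal I$. They preserve $k-2n$ and fix the modes with $k=2n$.

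The $z$-derivative at fixed $\theta$ is $\partial'=\partial_z-2\partial_V$, and
$$D=-\tfrac T2\partial'+\partial_v-(t-\tfrac T2)\partial_z .$$
Since $\partial'g^0=0$, it follows that
$$Dg^0\in\Theta^{-1}\mathcal I,\qquad\partial_t(\Psi_t\phi)+D(g^0\Psi_t\phi)-\Psi_t\phi_t\in\Theta^{-1}\mathcal I\quad\text{for }\phi\in\mathcal B. \tag{3.5}$$

Up to a negligible term, $\Psi_tf^-$ has spectrum in $|\xi|\ge L/2$. Before and after the kick this follows from (3.4). During the kick it holds because $k-2n=\pm1$. So
$$f^0=(1-\psi(4\xi/L))\,\Pi\Psi_tf^-$$
differs negligibly from $\Psi_tf^-$. Define
$$U^0=U^\sharp+(D^{-1}f^0,\ D^{-2}f^0_z,\ 0,\ 0).$$
This state has size $1$, and $DB^0-f^0\in h\mathcal B$.

For any state of size $1$ we have $\Gamma\in h\mathcal I$ and $D\Gamma\in h\mathcal B$. Hence $B\Gamma_z\in h^2\mathcal I$, and $B\,D\Gamma$ and $gB_z$ lie in $h^2\mathcal B$. These terms gain a factor $h$. Apart from cutoff errors,
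$$E_1(U^0)=D^{-1}\big(f^0_t+D(g^0f^0)\big)+g^0DB^\sharp,$$
where $D^{-1}$ acts on frequencies $|\xi|\gtrsim L$. So by (3.5), $E(U^0)$ has size $\Theta^{-1}$.

The same product estimates give the following. Suppose $U-U^0$ has size $\Theta^{-1}$, and $U'=(B,w,g,p)$ has size $\delta\le\Theta^{-1}$. Then
$$E(U+U')-E(U)-\mathsf E'U'\quad\text{has size }\delta/\Theta, \tag{3.6}$$
where
$$\mathsf E'U'=\big(B_t-w+g(1+f^0)+g^0DB,\ \ g+p_z,\ \ Dp+w_t\big).$$

### 3.4 Cancelling the other echoes

**Lemma 4.** *For every residual $r$ of size $1$, there is a state $U$ of size $1$, with $B(L)=w(L)=0$, such that $\mathsf E'U-r$ has size $\Theta^{-1}$.*

*Proof.* We subtract three states in turn. After each step, $r$ denotes the banded remainder, with terms of size $\Theta^{-1}$ discarded.

**Step 1.** Take $B=w=0$, $\hat p=(1-\psi(\xi))\hat r_3/(i\xi)$ and $g=r_2-p_z$. The remainder satisfies
$$r_1\in h\mathcal I,\qquad r_2=0,\qquad\langle D\rangle r_3\in h\mathcal B .$$

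**Step 2: control kicks.** Fix $\beta\in C_c^\infty(-1,1)$ with integral $1$. Set
$$g=h\sum_{(k,n)\in\mathcal P}\beta(t-t_{k,n})\,c_{k,n}(v)\,e^{i(kz+nV)},\qquad p=-\partial_z^{-1}g,$$
where the $c_{k,n}$ are the coefficients of a real, banded, time-independent element of $\mathcal B$. Then $\langle D\rangle^2p\in h\mathcal B$ and $Dg\in h\mathcal I$. Let
$$\tilde f=\Psi_t\int_L^t\Psi_{t'}^{-1}D(r_1-gf^0)\,dt'\ \in\mathcal B .$$
We claim that the $c_{k,n}$ can be chosen so that
$$\sum_{(k,n)\in\mathcal P,\ |k|\le\Lambda}\tilde f_{k,n}(t_{k,n})\,e^{i(kz+nV)}\in\Theta^{-1}\mathcal B. \tag{3.7}$$

Let $e_{k,n}$ be the coefficients of this sum when $g=0$. They define an element of $\mathcal B$. Up to $h\mathcal B$, the kick $(k,n)$ adds to $\tilde f$ the term
$$-c_{k,n}e^{i(kz+nV)}(\partial_V-s\partial_z)f^\mp,\qquad s=n/k. \tag{3.8}$$
For $s<1/2$ the profile is $f^-$, and the term is later acted on by $\Psi_t$. For $s>1/2$ the profile is $f^+$. For $s=1/2$ it is also $f^+$ once the main kick is over, because $\Psi_t$ commutes with $\partial'$ and with multiplication by functions of $(\theta,v)$.

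A kick affects (3.7) only through modes with strictly later critical time. Modes with the same critical time are unaffected because $f^0$ has spectrum in $|\xi|\ge L/4$. By reality it suffices to treat $n\ge1$.

*Modes with $k\ge2n$.* By (3.8), the only earlier kick that reaches $(k,n)$ is $(k+1,n)$. The operator $\Psi_t$ has no effect on these modes at their critical times. So we set
$$\frac{i\varepsilon\chi n}{2(k+1)}\,c_{k+1,n}=e_{k,n}.$$
Division by $\chi$ is continuous on the modes $n\neq0$. This determines all kicks with $s<1/2$. We absorb their later effects into the $e_{k,n}$.

*Modes with $n<k<2n$.* Write a remaining kick as $(k,n)=(2n-d,n)$ with $0\le d<n$. Then (3.8) equals
$$\frac{i\varepsilon\chi}2c_{k,n}\sum_{j\ge-1}a_j\frac{n+jd}{k}\Big(e^{i((1-d)z+(n+j)\theta)}-e^{i(-(d+1)z+(n-j)\theta)}\Big).$$
Here $n+jd>0$. An output $(k',n')$ in the first family has $k'>0$ and $n'-sk'=-(n+jd)/k<0$, so its critical time has passed. An output in the second family has $n'-sk'>0$. It lies in $\mathcal P$ and has a later critical time exactly when $n-j\ge d+2$.

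The conditions therefore decouple in $d$. Put $b_n=n\,c_{2n-d,n}/(2n-d)$ and set $b_{d+1}=0$. We must solve
$$\sum_{j\ge-1}a_j\Big(1+\frac{jd}{n+j}\Big)b_{n+j}=\frac{2}{i\varepsilon\chi}\,e_{2n-d-1,n},\qquad n\ge d+2 .$$
We have $|jd/(n+j)|\le|j|$. So the operator on the left is $I+O(a)$ in the norm $\sum_n\int e^{\rho(n+|\eta|)}|\hat b_n|\,d\eta$, uniformly in $d$ and in $0\le\rho\le1$. It also commutes with multiplication by $v$. For small absolute $a$, a Neumann series solves the system in every seminorm of $\mathcal A$. Applying $\Pi$ to the resulting coefficients causes a negligible error. This proves (3.7).

Now put
$$G=\Pi\big(r_1-g(1+f^0)-g^0\tilde f\big)\in h\mathcal I,\qquad f=\int_L^tDG\,dt' .$$
By (3.5), $f-\tilde f\in\Theta^{-1}\mathcal B$. For each $(k,n)\in\mathcal P$, subtract $\beta(t-L-1)\hat f_{k,n}(t_{k,n})/(i\xi)$ from $\hat G_{k,n}$. On the support of this term, $|\xi|\ge T/2$. So by (3.7) the change lies in $\Theta^{-1}h\mathcal I$. After this change, $f_{k,n}(t_{k,n})=0$ exactly.

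Thus $\hat f_{k,n}=\int_{t_{k,n}}^ti\xi\hat G_{k,n}\,dt'$, which gives $\langle D\rangle^{-1}f\in h\mathcal B$ on $\mathcal P$. The same bound holds on the other modes $(k,n)\ne(0,0)$, where $|\xi|\ge L/2$. For $(k,n)\ne(0,0)$ define
$$\hat B=(1-\psi(\xi))\frac{\hat f}{i\xi},\qquad\hat w=\frac{k\hat B}{\xi}.$$
Put $B_{0,0}=\int_L^tG_{0,0}\,dt'$ and $w_{0,0}=0$.

Then $(B,w,g,p)$ has size $1$, and $DB-\tilde f\in\Theta^{-1}\mathcal B$. For $(k,n)\ne(0,0)$,
$$\hat B_t-\hat w-\hat G=-\psi(\xi)\hat G+k\psi'(\xi)\frac{\hat f}{i\xi},$$
which lies in $h\mathcal B$ and is supported in $|\xi|\le2$. After subtracting this state, the remainder satisfies
$$\langle D\rangle^2r_1\in h\mathcal B,\qquad r_2=0,\qquad\langle D\rangle r_3\in h\mathcal B,$$
and it has no $(0,0)$ mode. Its modes outside $\mathcal P$ already have size $\Theta^{-1}$.

**Step 3: the critical times.** On $\mathcal P$, solve (3.3) with $w(L)=0$. The source $k\xi r_1+k^2r_3$ lies in $h\mathcal I$, so $\langle D\rangle^2w$ and $\langle D\rangle^2p$ lie in $h\mathcal B$.

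Multiply each mode by $\psi_{k,n}$, and subtract the unit kick applied to $\int\psi_{k,n}g\,dt$. The new state solves (3.2) up to size $\Theta^{-1}$. Moreover $g=\gamma_t$, where $\gamma\in h\mathcal B$ and $\gamma_{k,n}$ is supported in $|t-t_{k,n}|\le2\Theta$.

Since $DB\in h\mathcal B$, the term $g^0DB$ in $\mathsf E'$ is small. Only $gf^0$ remains. The product $\gamma f^0$ has spectrum in $|\xi|\gtrsim L$, so we may add the state
$$B'=-\gamma f^0,\qquad w'=D^{-1}B'_z\in h^2\mathcal B,\qquad g'=p'=0 .$$
It satisfies
$$B'_t-w'+g^0DB'+gf^0=-\gamma(f^0_t+g^0Df^0)-g^0f^0D\gamma-w' .$$
Each term on the right lies in $\Theta^{-1}h\mathcal I$. For the first, use (3.5). For the second, use $D\gamma\in\Theta h\mathcal B$. The third has time support of measure $O(\Lambda^2\Theta)$. Finally, $w'_t\in h^2\mathcal B$ is an admissible error in the third component. ∎

Iterate Lemma 4 finitely many times, using (3.6), and then apply $\Pi$. This gives:

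**Proposition 5.** *For every $N$ there is a banded state $U$, with $|k|\le\Lambda$, such that $U-U^0$ has size $\Theta^{-1}$ and $E(U)$ has size $T^{-N}$. The functions $B(L)$ and $w(L)$ do not depend on $V$.*

## 4. The two ends

In this section $0\le t\le L$ and $\tau=1+t$. Constants depend only on $K$. Define
$$\|\phi\|_\rho=\sum_{j\le K}\sum_{k,n}\int e^{\rho(|k|+|n|+|\eta|)}|\partial^j_\eta\hat\phi|\,d\eta,\qquad|\phi|=\|\phi\|_\rho+\|D\phi\|_\rho+\tau\|\phi_z\|_\rho .$$
Let $|\phi|^\circ$ be the second norm without the factor $\tau$. For $\zeta=(A,B)$ put
$$\mathcal N_\rho(\zeta)=\sup_t\big(\tau|A|+\tau^2|\dot A|+|B|+\tau|\dot B|\big).$$

**Lemma 6.** *Let $B_*,w_*$ be real, with spectrum in $|k|\le\Lambda$. Suppose $|B_*|+L|w_*|\le\epsilon$ at $t=L$ with $\rho=1/4$, where $\epsilon$ is small. Put*
$$J_*=1+DB_*|_{t=L},\qquad W_*=1-\partial_zw_*+\{B_*,w_*\}.$$
*Then there is $\zeta=(A,B)$, of class $C^1$ in $t$, with $\zeta(L)=(0,B_*)$ and $\mathcal N_{1/8}(\zeta)\lesssim\epsilon$, which has the following properties.*

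1. *For $X=z+tv+A$ and $Y=v+B$, the functions $J-J_*$, $\dot J$ and $W-W_*$ are $O(T^{-\infty})$ in $\|\cdot\|_{1/16}$.*
2. *With an error $O(\epsilon^2)$ in $\|\cdot\|_{1/8}$,*
$$B_z(0)=\partial_zB_*-\int_0^L(\partial_z^2+D^2)^{-1}\partial_z^2(J_*-W_*)\,dt. \tag{4.1}$$
3. *If the data do not depend on $V$, neither does $\zeta$.*

*Proof.* The equations $J=J_*$ and $W=W_*$ read
$$\begin{aligned}A_z+DB&=s_1:=J_*-1-\{A,B\},\\ A_z+D\dot A-\dot B_z&=s_2:=W_*-1-\{A,\dot A\}-\{B,\dot B\}.\end{aligned}\tag{4.2}$$
Since $\overline{\{P,Q\}}=D\overline{P_zQ}$, their $z$-means follow from
$$\overline B=\overline{B_*}-\overline{A_zB},\qquad\overline{\dot A}=\overline{w_*\partial_zB_*}-\overline{A_z\dot A+B_z\dot B},\qquad\overline A(L)=0. \tag{4.3}$$
For $k\ne0$, put $\sigma_j=-i\hat s_j$. Direct substitution shows that (4.2) is solved by
$$\hat A=\frac{k\sigma_1}\Delta+\xi q,\quad\hat B=\frac{\xi\sigma_1}\Delta-kq,\quad\dot q=\frac{\sigma_2}\Delta-\frac{2k^2\sigma_1}{\Delta^2},\quad q(L)=-\frac{k\hat B_*}{\Delta(L)}. \tag{4.4}$$

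Project the quadratic terms onto $|k|\le\Lambda$. Then (4.3)–(4.4) take the form $\zeta=\zeta^0+\mathcal Q(\zeta,\zeta)$, with $\mathcal Q$ bilinear. We use the product estimates
$$\|\{P,Q\}\|_\rho+|\overline{P_zQ}|\lesssim\min\big(\tau^{-1}|P||Q|,\ |P|^\circ|Q|^\circ\big). \tag{4.5}$$

*First estimate.* Put $\lambda=|n|T+|k|\tau$. It increases with $t$, and $|k|/\lambda\le1/\tau$. For $0<|k|\le\Lambda$,
$$\lambda/\langle\eta\rangle\lesssim\Delta^{1/2}\lesssim\langle\eta\rangle\lambda .$$
Moreover $\Delta^{1/2}\approx\lambda$ on the support of $\varpi=\psi(\eta/(c_0\tau))$, for a small absolute $c_0$. This support grows with $t$.

By (4.5), with $\rho=1/4$,
$$\|s_1\|_\rho+\tau\|\dot s_1\|_\rho+\tau^2\|s_2\|_\rho\lesssim F:=\epsilon+\mathcal N_\rho(\zeta)^2 .$$
On the support of $\varpi$, (4.4) therefore gives $\|\lambda^2\dot q\|_\rho\lesssim F\tau^{-2}$ and $\|\lambda^2q\|_\rho\lesssim F\tau^{-1}$. Insert these bounds in (4.4) and its time derivative, and use (4.5) in (4.3). We obtain
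$$\mathcal N_{1/4}\big(\varpi(\zeta^0+\mathcal Q(\zeta,\zeta))\big)\lesssim\epsilon+\mathcal N_{1/4}(\zeta)^2,$$
together with the corresponding bilinear bound. Without $\varpi$, the same bounds hold with a loss $\langle\eta\rangle^C$.

By contraction there is $\zeta'$ with $\zeta'=\varpi(\zeta^0+\mathcal Q(\zeta',\zeta'))$ and $\mathcal N_{1/4}(\zeta')\lesssim\epsilon$.

*Second estimate.* With $\rho=1/8$, put
$$\mathcal H(\zeta)=\sup_te^{c_0t/16}\big(|\zeta|^\circ+|\dot\zeta|^\circ\big).$$
This norm dominates $\mathcal N_{1/8}$. The remainder $R=(1-\varpi)(\zeta^0+\mathcal Q(\zeta',\zeta'))$ is supported in $|\eta|\ge c_0\tau$. Lowering the radius from $1/4$ to $1/8$ therefore gives $\mathcal H(R)\lesssim\epsilon$.

For all frequencies, $\Delta(t)/\Delta(t')\lesssim\langle t-t'\rangle^2$. So when $q(L)=0$, (4.4) yields
$$|\zeta_{\ne}|^\circ+|\dot\zeta_{\ne}|^\circ\lesssim\|s_1\|_\rho+\|\dot s_1\|_\rho+\|s_2\|_\rho+\int_t^L\langle t'-t\rangle^2\big(\|s_1\|_\rho+\|s_2\|_\rho\big)\,dt' .$$
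With (4.3) and (4.5), this gives
$$\mathcal H(\mathcal Q(\zeta_1,\zeta_2))+\mathcal H(\mathcal Q(\zeta_2,\zeta_1))\lesssim\mathcal N_{1/8}(\zeta_1)\,\mathcal H(\zeta_2).$$
A second contraction solves
$$\zeta''=R+\mathcal Q(\zeta'+\zeta'',\zeta'+\zeta'')-\mathcal Q(\zeta',\zeta'),\qquad\mathcal H(\zeta'')\lesssim\epsilon .$$
Then $\zeta=\zeta'+\zeta''$ solves the projected system, and $\mathcal N_{1/8}(\zeta-\zeta^0)\lesssim\epsilon^2$.

*Conclusions.* The projection error is $O(e^{-\Lambda/16})$ in $\|\cdot\|_{1/16}$, which gives property 1. For $\zeta^0$, equations (4.2) imply $(\partial_z^2+D^2)\dot B=\partial_z(J_*-W_*)$, which gives property 2. Property 3 is preserved by the iterations.

At $t=L$ we have $DA=(B-B_*)_z$, and $A_z+D(B-B_*)$ is the projection of $-\{A,B\}$. Together with (4.3), this gives $|A|^\circ+|B-B_*|^\circ\lesssim\epsilon|A|^\circ$. Hence $\zeta(L)=(0,B_*)$. ∎

## 5. Proof of Theorem 1

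We may assume $m\ge3$. We choose $a$ first, then $\varepsilon_0$, then $N=N(m,\ell)$, and finally $T$. The symbol $o(1)$ refers to $T\to\infty$. Let $U$ be given by Proposition 5.

**Data for the ends.** At $t=L$ and at $t=T-L$, every banded mode with $k\ne0$ has $|\xi|\gtrsim L|k|$. At these times, in every seminorm, $B=o(1)$ and
$$DB(L)=f^-+o(1),\qquad DB(T-L)=f^++o(1).$$
Since $Dw=B_z$, the pair $(B,w)(L)$ satisfies the hypothesis of Lemma 6 with $\epsilon=C\varepsilon$.

At the other end we reverse time. Put $t^\flat=T-t$ and $z^\flat=-z-V$. This preserves $D$ and reverses the sign of $\partial_z$. Use the data $(B,-w)(T-L)$, written in the variables $(z^\flat,V,v)$. The new frequencies are $(-k,n-k)$, and
$$|k|+|n-k|\le3|n|+2|k-2n| .$$
So the seminorms of $\mathcal A$ control $\|\cdot\|_{1/4}$, and Lemma 6 applies again. Call its solution $(A^\flat,B^\flat)$.

**Gluing.** Set $V=Tv$, and label particles by their coordinates $\alpha=(z,v)$ at time $L$. Define $\Phi$ on three intervals.

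* On $[0,L]$, use the first solution from Lemma 6.
* On $[L,T-L]$, move particles by $(\dot z,\dot V,\dot v)=(-t,T,1)\,g$, and put $\Phi=(z+tv,\ v+B)$.
* On $[T-L,T]$, put $\Phi=(-z^\flat-t^\flat v-A^\flat,\ v+B^\flat)$, where $(z^\flat,v)$ are the particle's coordinates at time $T-L$.

The map $\Phi$ is continuous in time. On the middle interval,
$$\int T\|g\|_{C^j}\,dt\le C_j'a+o(1),\qquad\int\|Dg\|_{L^\infty}\,dt=o(1).$$
So the flow in $(z,V,v)$ has bounded derivatives and is $O(a)$-close to the identity in $C^1$. It changes $v$ by $O(h)$, with all derivatives. The induced flow in $(z,v)$ has Jacobian $1+o(1)$.

All displacements decay like $\langle v\rangle^{-K}$. Hence $\varphi$ and $\dot\varphi$ are bounded in $H^{m+4}_{\ell+2}$ by $T^{C}$, with an exponent independent of $N$. At each junction, (3.1) shows that the values of $W$ on the two sides agree up to the errors already estimated. So $\dot J$ and $W-W_0$ are $O(T^{C-N})$ in $H^{m+1}_{\ell+2}$.

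We check (2.2). By (3.1) and Lemma 6, each of $J,W,\kappa$ equals $1+O(\varepsilon)+o(1)$. On the first interval, $\partial_1X=1+O(\varepsilon)$. On the second, $X=z+(t/T)V$, so $\partial_1X=1+O(a)$. On the third, $\partial_1z^\flat=-1+O(a)$ and $\partial_1v=O(h)$. Both $\partial_{z^\flat}A^\flat$ and the total $v$-derivative $(D+t^\flat\partial_{z^\flat})A^\flat$ are $O(\varepsilon)$. So there $\partial_1X=1+O(a+\varepsilon+L/T)$.

For large $N$, Lemma 3 applies with weight $\ell+1$. It gives an exact solution, with corrections $\Xi$ and $W_1$ smaller than any prescribed power of $1/T$.

**The initial datum.** The solution of Lemma 6 on $[0,L]$ does not depend on $V$. So $\Phi(0)-\mathrm{id}$, $J_0-1$ and $W_0-1$ are $O_j(\varepsilon)$ in $H^j_{\ell+1}$ for every $j$. By (2.1), the exact initial vorticity is $O_j(\varepsilon)$ in $H^j_{\ell+1}$ for $j\le m$. It has integral zero. Hence $\|u_0\|_{H^j_\ell}\le C_j\varepsilon$ for $j\le m$, with $C_j$ independent of $m$ and $T$.

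**The echo.** At time $T$ use the labels $(x_0,v)$, where $x_0=-z^\flat$. The particle with these labels is at $(x_0,v)+O(\varepsilon)$. By (2.1), the measure $\omega\,dx\,dy$ pulls back to $(J_*-W_*+o(1))\,dx_0\,dv$. Moreover $J_*-W_*=f^++o(1)$, and
$$f^+=\varepsilon\chi\,\mathfrak a\cos x_0+\varepsilon\chi\sum_{j\ge0}a_j\cos\big((2j+1)x_0-(j+1)V\big).$$

Fix a nonzero function $0\le\phi\in C_c^\infty(-1,1)$. Since $\partial_x\omega=\Delta_{x,y}u_2$,
$$\mathcal E(t):=\int\omega\,\phi(y)\cos x\,dx\,dy=-\int u_2\,\Delta_{x,y}\big(\phi(y)\sin x\big)\,dx\,dy .$$
The terms $j\ge0$ oscillate in $V=Tv$ and contribute $o(1)$. Hence
$$\mathcal E(T)=\pi\varepsilon\int\chi\,\mathfrak a\,\phi\,dv+O(\varepsilon^2)+o(1).$$
The transport equation and the bound $\|u\|_{L^\infty}\lesssim\|\omega_0\|_{L^1\cap L^\infty}$ give $|\mathcal E'(t)|\lesssim\varepsilon$ for all $t$. The lower bound on $u_2$ for $|t-T|\le c$ follows.

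**The gradient.** In the same labels, the vorticity is $\omega_*=1-W_*/J_*$, up to the small corrections. We have $\omega_*=f^++O(\varepsilon^2)+o(1)$ in $C^1$ of the variables $(x_0,V,v)$. Since $(\partial_x\omega)\circ\Phi=\{\omega\circ\Phi,Y\}/J$,
$$T^{-1}(\partial_x\omega)\circ\Phi=-J_*^{-1}\,\partial_V\omega_*\,\partial_{x_0}B^\flat(0)+o(1).$$

In (4.1), the modes that depend on $V$ contribute $o(1)$. So $\partial_{x_0}B^\flat(0)=\varepsilon b+O(\varepsilon^2)+o(1)$, where $b$ is obtained by applying the positive multiplier
$$\int_0^\infty\frac{dt}{1+(\eta-kt)^2},\qquad k=\pm1,$$
to $\chi\mathfrak a\cos z^\flat$. The functions $b$ and $\varepsilon^{-1}\partial_Vf^+$ are nonzero, real analytic and independent of $\varepsilon$. So their product is nonzero. Averaging its square over the fast variable $V=Tv$ gives $\|\partial_x\omega(T)\|_{L^2}\ge c\varepsilon^2T$.

**Compact support.** Two solutions satisfy
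$$\tfrac{d}{dt}\|u-u'\|_{L^2}\le(1+\|\nabla u\|_{L^\infty})\,\|u-u'\|_{L^2}. \tag{5.1}$$
Also, $\|\partial_x\omega\|_{L^2}$ is lower semicontinuous under $L^2$ convergence of $u$. So we may approximate $u_0$ in $H^m_\ell$ by divergence-free $C_c^\infty$ fields and keep all the conclusions, after adjusting the constants. ∎

## 6. Proof of Theorem 2

If $w$ solves (1.1), so does $w^R(t,x,y)=w(t,x-Rt,y-R)$. Let $u,w$ be $H^3$ solutions, and fix $T$. Then $u+w^R$ solves (1.1) up to the error $u\cdot\nabla w^R+w^R\cdot\nabla u$. This error tends to $0$ in $L^1(0,T;L^2)$ as $R\to\infty$.

Let $\tilde u^R$ be the solution with datum $u(0)+w^R(0)$. The energy estimate (5.1), with this forcing term, gives
$$\sup_{0\le t\le T}\|\tilde u^R-u-w^R\|_{L^2}\to0\qquad(R\to\infty). \tag{6.1}$$

**(a)** Let $O_n$ be the set of data for which some $t>n$ satisfies
$$\|u_2(t)\|_{L^2}>n\varrho(t)\quad\text{and}\quad\|\partial_x\omega(t)\|_{L^2}>n\,t\varrho(t).$$
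This set is open, by (5.1) and lower semicontinuity.

To prove density, fix a datum $u_0$ and a neighbourhood of it. Take $w$ from Theorem 1, with $m$ large and $\varepsilon$ small, so that $u_0+w^R(0)$ lies in that neighbourhood for all $R$. Choose $T>n$ so large that $c\varepsilon^2>n\varrho(T)$. By (6.1), the field $\tilde u^R(T,x+RT,y+R)$ converges weakly in $L^2$ to $w(T)$. Weak lower semicontinuity shows that $u_0+w^R(0)\in O_n$ for large $R$.

By Baire's theorem, $\bigcap_nO_n$ is residual.

**(b)** Fix a small $\varepsilon$ and take $\ell=1$. Let $T_n=T_*+nc$, with $T_*$ large. Let $w^n$ be given by Theorem 1 with time $T_n$ and regularity $m_n\ge m+2$, where $m_n\to\infty$ slowly. The data $w^n(0)$ are bounded in every $C^j$, and have $C^m$ norm at most $\delta$.

Let $u^{(n)}$ be the solution with datum $\sum_{j\le n}(w^j)^{R_j}(0)$. Put $\Sigma_n=\mathbb T\times[R_n-1,R_n+1]$. By (6.1), we can choose $R_n$ inductively so large that the initial supports are disjoint and, for $t\le T_n+c$,
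$$\|u^{(n)}-(w^n)^{R_n}\|_{L^2(\Sigma_n)}\le\frac{c\varepsilon}4,\qquad\|u^{(n)}-u^{(n-1)}\|_{L^2(\Sigma_j)}\le2^{-n-2}c\varepsilon\quad(j<n).$$

The vorticities of the $u^{(n)}$ are uniformly bounded. On the nonzero $x$-modes, the Biot–Savart kernel decays exponentially in $y$. The mean flow satisfies $\partial_y\overline{u_1}=-\overline\omega$ and $\partial_t\overline{u_1}=\overline{u_2\omega}$. So the usual logarithmic and Schauder estimates bound $u^{(n)}$ in every $C^j$, on bounded time intervals, uniformly in $n$.

A subsequence therefore converges locally smoothly to a global solution $u$, with the stated bounds and with $\overline{u_2}=0$. It satisfies
$$\|u_2(t)\|_{L^2(\Sigma_n)}\ge c\varepsilon/2\qquad\text{for }|t-T_n|\le c .$$
These intervals cover all large times, so $\liminf_{t\to\infty}\|u_2(t)\|_{L^\infty}>0$. ∎
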